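# Unconditional bases in nonseparable $L_p$ spaces: the Enflo–Rosenthal problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Enflo and Rosenthal proved in 1973 that if $\mu$ is finite and $1<p<\infty$, $p\ne2$, then $L_p(\mu)$ has no unconditional basis when its density character is at least $\aleph_\omega$. The smaller uncountable densities were left open. We prove in ZFC that every $L_p(\mu)$ of density $\aleph_1$ has an unconditional basis. Under square principles, and so under $V=L$, the same holds for every density below $\aleph_\omega$. The main step is an extension of Paley's theorem to Haar systems indexed by convex geometries.

## 1. Introduction

Throughout, $1<p<\infty$. A family $(h_i)$ of nonzero vectors is an *unconditional basis* of a Banach space if its span is dense and there is a constant $C$ such that
$$\Big\|\sum m_ic_ih_i\Big\|\le C\Big\|\sum c_ih_i\Big\|$$
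for all finite sums and all $|m_i|\le1$. We use real scalars. The complex case follows by taking real and imaginary parts.

**Previous results.** Let $\mu$ be a finite measure and let $p\neq2$.

* If $L_p(\mu)$ is separable, it has an unconditional basis, by the theorem of Paley and Marcinkiewicz on the Haar system.
* If $L_p(\mu)$ has density at least $\aleph_\omega$, it has none. This is the theorem of Enflo and Rosenthal [ER].

Johnson and Schechtman [JS, Introduction] record the case of density $\aleph_1$ as undecided. I know of no earlier answer for any density $\aleph_n$ with $1\le n<\omega$, even under additional axioms.

**New results.** Give $\Omega_X=\{-1,1\}^X$ its usual product probability.

**Theorem A (ZFC).** *There is an orthogonal system of $\{0,\pm1\}$-valued functions on $\Omega_{\omega_1}$ that is an unconditional basis of $L_p(\Omega_{\omega_1})$ for every $1<p<\infty$. Every space $L_p(\mu)$ of density at most $\aleph_1$ has an unconditional basis.*

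**Theorem B.** *Let $2\le n<\omega$, and assume Jensen's principle $\square_{\omega_j}$ for $1\le j<n$. Then Theorem A holds with $\omega_n,\aleph_n$ in place of $\omega_1,\aleph_1$. In particular, if $V=L$, $\mu$ is finite and $p\ne2$, then*
$$L_p(\mu)\text{ has an unconditional basis}\iff \operatorname{dens}L_p(\mu)<\aleph_\omega .$$

Thus the bound of Enflo and Rosenthal cannot be lowered in ZFC. I do not determine whether the square hypotheses in Theorem B can be removed.

**Corollary C.** *For $p\neq2$, the statement "$L_p(\{-1,1\}^{\mathfrak c})$ has an unconditional basis" is independent of ZFC. Under the continuum hypothesis, every ultrapower of $\ell_p$ or $L_p[0,1]$ over $\mathbb N$ has an unconditional basis.*

**Method.** Our argument resembles the technique behind the stabilization theorem of Dosev, Johnson and Schechtman [DJS, Appendix], which develops [JMST]. They build Haar systems by multiplying indicator functions by fresh Rademacher functions. They estimate these systems through the *squared* square function, which is positive and additive over disjoint Haar blocks. This moves the problem to $L_{p/2}$, where a change of density reduces it to an $L_1$ estimate.

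We also use a square function and a change of density, although we use no theorem of [DJS]. The obstacle is that one density must now serve uncountably many incompatible filtrations. The new ingredient is Lemma 3.1. It provides a square function $S$ such that the single pointwise inequality $SW\le KW$ makes $W$ an $A_2$ weight for all these filtrations at once. We produce such weights by Rubio de Francia's iteration [R], and we reach all exponents by doubling, in the manner of Cotlar [C].

**Notation.** Let $r_x$ be the coordinate functions on $\Omega_X$, and put $r_A=\prod_{x\in A}r_x$ for finite $A$. Let $E_F$ be conditional expectation onto the coordinates in $F$. Thus $E_Fr_A=r_A$ if $A\subseteq F$, and $E_Fr_A=0$ otherwise. We write $\mathbb E$ for expectation and $[X]^{<\omega}$ for the family of finite subsets of $X$.

## 2. The Haar system of a geometry

**Definition.** A *$k$-geometry* on a set $X$ is a map $e:[X]^{<\omega}\to[X]^{<\omega}$ such that $e(A)\subseteq A$ and $|e(A)|\le k$ for all $A$, and:

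* **(G1)** if $B\subseteq A$, then $e(A)\cap B\subseteq e(B)$;
* **(G2)** if $e(A)\subseteq B\subseteq A$, then $e(B)=e(A)$;
* **(G3)** $e$ is finite-to-one.

One should think of $e(A)$ as the set of extreme points of $A$. Conditions (G1) and (G2) are the standard description of a convex geometry by its extreme points [EJ, K]. A $k$-geometry restricts to a $k$-geometry on every subset of $X$.

Call a finite set $T$ *free* if $e(T)=T$. Every $e(A)$ is free by (G2), and subsets of free sets are free by (G1). Call a finite set $F$ *closed* if $e(A)\subseteq F$ implies $A\subseteq F$.

**Lemma 2.1.**

(a) *For each free $T$ there is a finite set $\overline T$ such that $e(A)=T$ if and only if $T\subseteq A\subseteq\overline T$.*

(b) *$\overline T$ is the smallest closed set containing $T$. In particular, every finite $A$ lies in the closed set $\overline{e(A)}$.*

(c) *If $F\subseteq G$ are closed, there are closed sets*
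$$F=G_0\subset G_1\subset\dots\subset G_m=G,\qquad G_j\setminus G_{j-1}=\{x_j\},\qquad x_j\in e(G_j).$$

We call a sequence as in (c) a *path* from $F$ to $G$.

*Proof.* First observe that
$$e(A)\subseteq B\ \Longrightarrow\ e(A\cup B)=e(B).\tag{1}$$
Indeed, (G1) gives $e(A\cup B)\subseteq e(A)\cup e(B)\subseteq B$, so (G2) applies.

(a) The family $\{A:e(A)=T\}$ contains $T$, is finite by (G3), and is closed under unions by (1). Let $\overline T$ be its largest member and apply (G2).

(b) If $e(A)\subseteq\overline T$, then $e(A\cup\overline T)=T$ by (1), so $A\subseteq\overline T$. Thus $\overline T$ is closed. A closed set containing $T=e(\overline T)$ contains $\overline T$ by definition.

(c) Suppose $F\ne G$. Since $F$ is closed, there is $x\in e(G)\setminus F$. We claim that $G\setminus\{x\}$ is closed. If $e(A)\subseteq G\setminus\{x\}$, then $A\subseteq G$. Also $x\notin A$, since otherwise (G1) would give $x\in e(A)$. This proves the claim, and induction on $|G\setminus F|$ finishes the proof. ∎

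For free $T$ and $\varepsilon\in\{-1,1\}^{\overline T\setminus T}$, define
$$h_{T,\varepsilon}=r_T\prod_{x\in\overline T\setminus T}\frac{1+\varepsilon_xr_x}{2}.$$
These functions form the *Haar system of $e$*. For example, $e(A)=\{\max A\}$, with $e(\emptyset)=\emptyset$, is a $1$-geometry on $\omega$, and it gives the classical Haar system.

For fixed $T$, the functions $h_{T,\varepsilon}$ have disjoint supports and form a basis of
$$\operatorname{span}\{r_A:T\subseteq A\subseteq\overline T\}=\operatorname{span}\{r_A:e(A)=T\}.\tag{2}$$
Hence the Haar system is orthogonal and has the same span as the Walsh functions $r_A$. This span is dense in $L_p(\Omega_X)$. By Lemma 2.1(b), for closed $G$,
$$E_Gh_{T,\varepsilon}=\begin{cases}h_{T,\varepsilon},&T\subseteq G,\\0,&\text{otherwise.}\end{cases}\tag{3}$$

**Theorem 2.2.** *The Haar system of a $k$-geometry on $X$ is an unconditional basis of $L_p(\Omega_X)$, with a constant depending only on $p$ and $k$.*

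## 3. Proof of Theorem 2.2

Any finitely many Haar functions belong to the Haar system of the restriction of $e$ to some finite closed set. We may therefore assume that **$X$ is finite**, provided that our estimates depend only on $p$ and $k$. All function spaces in this section are then finite dimensional, and $X$ itself is closed.

### 3.1. A square function that produces $A_2$ weights

For $T\subseteq X$, define a projection $P_T$ by
$$P_Tr_A=\begin{cases}r_A,&T\subseteq e(A),\\0,&\text{otherwise.}\end{cases}$$
In particular, $P_\emptyset$ is the identity. Put
$$Sg=\Big(\sum_{T\subseteq X}3^{|T|}(P_Tg)^2\Big)^{1/2}.$$
The map $S$ is continuous and positively homogeneous, and $S(g+g')\le Sg+Sg'$ pointwise.

**Lemma 3.1.** *For every closed $F$ and all functions $f,g$,*
$$\mathbb E\big[(E_Ff)^2(E_Fg)^2\big]\le\mathbb E\big[f^2(Sg)^2\big].\tag{4}$$
*Consequently, if $W>0$ and $SW\le KW$ pointwise, then*
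$$(E_FW)(E_FW^{-1})\le K\qquad\text{for every closed }F.\tag{5}$$

*Proof.* Take a path $(G_j)_{j=0}^m$ from $F$ to $X$, and write $E_j=E_{G_j}$. If $A\subseteq G_j$, then (G1) shows that $x_j\in A$ if and only if $x_j\in e(A)$. Checking on each $r_A$, we obtain
$$(E_j-E_{j-1})P_T=E_jP_{T\cup\{x_j\}}.\tag{6}$$

For real numbers $a,b,s,t$ and a uniform random sign $r$,
$$\mathbb E_r\Big[(a+sr)^2\big((b+tr)^2+3t^2\big)\Big]=a^2b^2+(sb+2at)^2+4s^2t^2\ \ge\ a^2b^2 .$$
For any function $u$, we can write $E_jf=a+sr_{x_j}$ and $E_ju=b+tr_{x_j}$, where $a,b,s,t$ depend only on the coordinates in $G_{j-1}$. Here $a=E_{j-1}f$ and $b=E_{j-1}u$. Therefore
$$\mathbb E\big[(E_{j-1}f)^2(E_{j-1}u)^2\big]\le\mathbb E\Big[(E_jf)^2\big((E_ju)^2+3(E_ju-E_{j-1}u)^2\big)\Big].\tag{7}$$

Now set
$$\Lambda_j=\sum_{T\subseteq\{x_1,\dots,x_j\}}3^{|T|}\,\mathbb E\big[(E_jf)^2(E_jP_Tg)^2\big].$$
Apply (7) to $u=P_Tg$ for each $T\subseteq\{x_1,\dots,x_{j-1}\}$, multiply by $3^{|T|}$, and sum. By (6), the result is $\Lambda_{j-1}\le\Lambda_j$. The left side of (4) is $\Lambda_0$. Since $E_m$ is the identity, $\Lambda_m$ is at most the right side. This proves (4).

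For (5), let $B$ be an atom of the algebra generated by the coordinates in $F$. Taking $g=W$ and $f=\mathbf 1_BW^{-1}$ in (4) gives
$$\mathbb E\big[\mathbf 1_B(E_FW^{-1})^2(E_FW)^2\big]\le K^2\,\mathbb E\mathbf 1_B .$$
Both conditional expectations are constant on $B$, so (5) follows. ∎

### 3.2. Unconditionality in weighted $L_2$

We use the following standard theorem on the classical Haar system.

**Weighted Haar theorem** (see [Wi]). *Suppose that a weight $v>0$ on $[0,1]$ satisfies*
$$\Big(\frac1{|I|}\int_Iv\Big)\Big(\frac1{|I|}\int_Iv^{-1}\Big)\le K$$
*for all dyadic intervals $I$. Then the classical Haar system, including the constant function, is unconditional in $L_2(v)$, with a constant depending only on $K$.*

The version on $\mathbb R$ gives this one by periodic extension of $v$, since the projection onto the constants has norm at most $K^{1/2}$.

Write $\|f\|_W^2=\mathbb E[f^2W]$.

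**Lemma 3.2.** *There is a nondecreasing function $\Gamma:[1,\infty)\to[1,\infty)$ with the following property. Suppose that $W>0$ satisfies (5), that $(G_j)_{j=0}^m$ is a path, and that $f=E_{G_m}f$. Put $d_0=E_{G_0}f$ and $d_j=E_{G_j}f-E_{G_{j-1}}f$ for $j\ge1$. Then*
$$\Gamma(K)^{-1}\|f\|_W^2\le\sum_{j=0}^m\|d_j\|_W^2\le\Gamma(K)\|f\|_W^2 .$$

*Proof.* Replacing $W$ by $v=E_{G_m}W$ changes none of these norms. Jensen's inequality gives $v^{-1}\le E_{G_m}W^{-1}$. Hence $(E_{G_j}v)(E_{G_j}v^{-1})\le K$ for all $j$.

Fix the coordinates in $G_0$, and identify $r_{x_1},\dots,r_{x_m}$ with the first $m$ Rademacher functions on $[0,1]$. The weighted Haar theorem then applies to $v$. Integrating over the fixed coordinates, we get $\|\sum\pm d_j\|_W\le C(K)\|f\|_W$ for every choice of signs. A change of signs is an involution, so the reverse inequality holds with the same constant. Square and average over the signs. ∎

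For $f=\sum_hc_hh$, expanded in the Haar system of $e$, put
$$[f]_W^2=\mathbb E\Big[W\sum_hc_h^2h^2\Big].$$

**Lemma 3.3.** *If $W>0$ satisfies (5), then for every $f$,*
$$\Gamma(K)^{-k}\|f\|_W^2\le[f]_W^2\le\Gamma(K)^k\|f\|_W^2 .$$

*Proof.* Write $\Gamma=\Gamma(K)$. For closed $G$ and $T\subseteq e(G)$, let
$$V(T,G)=\operatorname{span}\{r_A:T\subseteq A\subseteq G\}.$$
We prove by downward induction on $|T|$ that
$$\Gamma^{-(k-|T|)}\|f\|_W^2\le[f]_W^2\le\Gamma^{k-|T|}\|f\|_W^2\qquad\text{for } f\in V(T,G).\tag{8}$$
The lemma is the case $T=\emptyset$, $G=X$.

The set $T$ is free and $\overline T\subseteq G$. Take a path $(G_j)_{j=0}^m$ from $\overline T$ to $G$, and write $f=\sum d_j$ as in Lemma 3.2. By (2), $d_0$ is a combination of the disjointly supported functions $h_{T,\varepsilon}$. Thus $[d_0]_W=\|d_0\|_W$, which proves (8) when $m=0$.

For $j\ge1$, we have $x_j\notin T$, and (G1) gives $T\cup\{x_j\}\subseteq e(G_j)$. In particular, $|T|=k$ forces $m=0$, which starts the induction.

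Suppose $m\ge1$. For $j\ge1$ we have $d_j\in V(T\cup\{x_j\},G_j)$. By the induction hypothesis, $[d_j]_W^2$ and $\|d_j\|_W^2$ agree up to the factor $\Gamma^{k-|T|-1}$. By (3), the functions $d_0,\dots,d_m$ involve disjoint sets of Haar functions, so
$$[f]_W^2=\sum_{j=0}^m[d_j]_W^2 .$$
Lemma 3.2 now gives (8). ∎

### 3.3. Doubling the exponent

Let $\mathcal M$ be the set of operators that are diagonal in the Haar system with entries in $[-1,1]$. Put
$$U_p=\sup_{M\in\mathcal M}\|M\|_{L_p\to L_p}.$$
This is finite because $X$ is finite. Orthogonality gives $U_2=1$. The operators in $\mathcal M$ are self-adjoint, so $U_p=U_q$ when $1/p+1/q=1$. We claim that
$$U_{2p}\le\sqrt2\;\Gamma\big(4\cdot3^kU_p\big)^k.\tag{9}$$

*Step 1: a bound for $S$ on $L_q$.* For signs $\theta=(\theta_T)$, let
$$M_\theta=\sum_T\theta_T3^{|T|/2}P_T.$$
By (2), this operator multiplies $h_{T',\varepsilon}$ by $\sum_{T\subseteq T'}\theta_T3^{|T|/2}$. That number has modulus at most $(1+\sqrt3)^k\le3^k$. Khintchine's inequality, applied pointwise, gives
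$$\|Sg\|_q\le2\big(\mathbb E_\theta\|M_\theta g\|_q^q\big)^{1/q}\le N\|g\|_q,\qquad\text{where } N=2\cdot3^kU_p .$$

*Step 2: the change of density.* Given $w>0$ with $\|w\|_q=1$, put
$$W=\sum_{j\ge0}(2N)^{-j}S^jw,$$
where $S^j$ is the $j$-th iterate of $S$. Then $W\ge w$ and $\|W\|_q\le2$. Sublinearity gives
$$SW\le\sum_{j\ge0}(2N)^{-j}S^{j+1}w\le2NW.$$
By Lemma 3.1, $W$ satisfies (5) with $K=2N$.

*Step 3: the estimate in $L_{2p}$.* For $M\in\mathcal M$ we have $[Mf]_W\le[f]_W$. Lemma 3.3 and Hölder's inequality give
$$\mathbb E[(Mf)^2w]\le\|Mf\|_W^2\le\Gamma(2N)^{2k}\|f\|_W^2\le2\,\Gamma(2N)^{2k}\|f\|_{2p}^2 .$$
The supremum of the left side over $w$ is $\|Mf\|_{2p}^2$. This proves (9).

Starting from $U_2=1$, inequality (9) bounds $U_{2^j}$ in terms of $j$ and $k$ alone. Riesz–Thorin interpolation and duality then bound every $U_p$ in terms of $p$ and $k$ alone. This proves Theorem 2.2. ∎

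## 4. Geometries on $\omega_n$

The closed sets of a $k$-geometry form a *$k$-ladder*: a lattice with finite principal ideals in which each element has at most $k$ lower covers. Ditor [D] constructed a $2$-ladder of size $\aleph_1$. Wehrung [We] obtained $3$-ladders of size $\aleph_2$ under additional axioms. Notaro [N1] obtained $(n+1)$-ladders of size $\aleph_n$ from square principles.

We need more than a ladder, because the paths in Lemma 2.1(c) must add one point at a time. We therefore give a complete construction. It is in the spirit of [N1] and of Todorcevic's $\rho$-functions [T].

For an infinite cardinal $\kappa$, the principle $\square_\kappa$ asserts that there are sets $C_\beta$, indexed by the limit ordinals $0<\beta<\kappa^+$, such that:

* $C_\beta$ is closed and unbounded in $\beta$, and has order type at most $\kappa$;
* $C_\delta=C_\beta\cap\delta$ whenever $\delta<\beta$ is a limit point of $C_\beta$.

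**The principle $\square_\omega$ is a theorem of ZFC:** take each $C_\beta$ to be cofinal of order type $\omega$.

**Lemma 4.1.** *Assume $\square_\kappa$. There are finite sets $\rho(\alpha,\beta)\subseteq\kappa+1$, for $\alpha\le\beta<\kappa^+$, such that $\rho(\beta,\beta)=\emptyset$ and:*

* **(R1)** *if $\alpha\le\gamma\le\beta$, then $\rho(\alpha,\beta)\,\triangle\,\rho(\alpha,\gamma)\subseteq\rho(\gamma,\beta)$;*
* **(R2)** *for each $\beta$ and each finite $Q$, only finitely many successor ordinals $\alpha\le\beta$ satisfy $\rho(\alpha,\beta)\subseteq Q$.*

*Proof.* For limit $\beta>0$, let $t(\beta)$ be the order type of $C_\beta$, and let $D_\beta$ be the set of limit points of $C_\beta$ below $\beta$. The set $D_\beta$ is closed in $\beta$. The coherence of the sets $C_\beta$ shows that $D_\delta=D_\beta\cap\delta$ for $\delta\in D_\beta$, and that $t$ is injective on $D_\beta$.

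We define $\rho(\cdot,\beta)$ by recursion on $\beta$, always with $\rho(\beta,\beta)=\emptyset$. We also maintain:

* **(R3)** if $\beta$ is a limit and $\delta\in D_\beta$, then $\rho(\delta,\beta)=\emptyset$.

Condition (R1) is trivial when $\gamma=\beta$, and there is nothing to do for $\beta=0$.

*Case 1: $\beta=\delta+1$.* Put $\rho(\alpha,\beta)=\rho(\alpha,\delta)$ for $\alpha\le\delta$. Conditions (R1) and (R2) are inherited from $\delta$.

*Case 2: $\beta$ is a limit and $D_\beta$ is bounded in $\beta$.* Then $\beta$ has cofinality $\omega$. Choose $\beta_0<\beta_1<\cdots$ with supremum $\beta$, where $\beta_0=\max(D_\beta\cup\{0\})$. Put
$$Q_0=\emptyset,\qquad Q_m=Q_{m-1}\cup\rho(\beta_{m-1},\beta_m)\cup\{m,t(\beta)\}\quad(m\ge1).$$
For $\alpha<\beta$, let $m(\alpha)$ be the least $m$ with $\alpha\le\beta_m$, and set
$$\rho(\alpha,\beta)=\rho(\alpha,\beta_{m(\alpha)})\cup Q_{m(\alpha)} .$$

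To check (R1), let $\alpha\le\gamma<\beta$, and put $l=m(\alpha)$ and $m=m(\gamma)$. Suppose $\xi\notin\rho(\gamma,\beta)$. Then $\xi$ lies in none of the sets $Q_l$, $\rho(\gamma,\beta_m)$ and $\rho(\beta_{j-1},\beta_j)$ for $1\le j\le m$. Repeated use of (R1) below $\beta$ gives
$$\xi\in\rho(\alpha,\beta)\iff\xi\in\rho(\alpha,\beta_l)\iff\xi\in\rho(\alpha,\beta_m)\iff\xi\in\rho(\alpha,\gamma).$$

For (R2), the inclusion $\rho(\alpha,\beta)\subseteq Q$ forces $m(\alpha)\in Q\cup\{0\}$ and $\rho(\alpha,\beta_{m(\alpha)})\subseteq Q$. Apply (R2) at these finitely many $\beta_m$.

For (R3), each $\delta\in D_\beta$ either equals $\beta_0$ or belongs to $D_{\beta_0}$. Hence $\rho(\delta,\beta)=\rho(\delta,\beta_0)=\emptyset$.

*Case 3: $\beta$ is a limit and $D_\beta$ is unbounded in $\beta$.* This case does not occur when $\kappa=\omega$. For $\alpha<\beta$, put $\rho(\alpha,\beta)=\rho(\alpha,\delta)$, where $\delta\in D_\beta$ and $\delta\ge\alpha$. By (R1) and (R3) below $\beta$, this does not depend on $\delta$. Conditions (R1) and (R3) at $\beta$ follow by taking $\delta$ large enough.

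For (R2), let $\alpha<\beta$ be a successor with $\rho(\alpha,\beta)\subseteq Q$. Let $\delta$ be the least element of $D_\beta$ with $\delta\geq\alpha$. Then $\delta>\alpha$, because $\delta$ is a limit, and $D_\delta\subseteq\alpha$. So $\delta$ was treated in Case 2, with initial term $\delta_0<\alpha$. Consequently
$$t(\delta)\in\rho(\alpha,\delta)=\rho(\alpha,\beta)\subseteq Q.$$
Since $t$ is injective on $D_\beta$, only finitely many $\delta$ can arise. Apply (R2) at each of them. ∎

**Proposition 4.2.** *If $\kappa$ carries a $k$-geometry and $\square_\kappa$ holds, then $\kappa^+$ carries a $(k+1)$-geometry.*

*Proof.* Using a bijection, fix a $k$-geometry $e$ on the set $\kappa+1$. Take $\rho$ from Lemma 4.1. It suffices to construct a $(k+1)$-geometry on the set $Y$ of successor ordinals below $\kappa^+$, since $|Y|=\kappa^+$.

For nonempty finite $A\subseteq Y$ with $\beta=\max A$, put
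$$R(A)=\bigcup_{\alpha\in A}\rho(\alpha,\beta),\qquad a_\xi(A)=\max\{\alpha\in A:\xi\in\rho(\alpha,\beta)\}\quad\text{for }\xi\in R(A).$$
Define $e'(\emptyset)=\emptyset$ and
$$e'(A)=\{\max A\}\cup\{a_\xi(A):\xi\in e(R(A))\}.$$
Clearly $e'(A)\subseteq A$ and $|e'(A)|\le k+1$.

The axioms are trivial for empty sets. Let $\emptyset\ne B\subseteq A$, and write $\gamma=\max B$ and $\beta=\max A$. For $\alpha\in B$, (R1) gives $\rho(\alpha,\gamma)\subseteq\rho(\alpha,\beta)\cup\rho(\gamma,\beta)$. Hence $R(B)\subseteq R(A)$.

*(G1).* Let $\alpha\in e'(A)\cap B$. If $\alpha=\gamma$, then $\alpha\in e'(B)$. Otherwise $\alpha<\gamma$, and $\alpha=a_\xi(A)$ for some $\xi\in e(R(A))$. The maximality of $\alpha$ gives $\xi\notin\rho(\gamma,\beta)$. By (R1),
$$\xi\in\rho(\eta,\gamma)\iff\xi\in\rho(\eta,\beta)\qquad\text{for all }\eta\in B.$$
Thus $\xi\in R(B)$ and $a_\xi(B)=\alpha$. By (G1) for $e$, we have $\xi\in e(R(B))$. So $\alpha\in e'(B)$.

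*(G2).* Suppose $e'(A)\subseteq B$. Then $\gamma=\beta$. For each $\xi\in e(R(A))$, the point $a_\xi(A)$ lies in $B$, so $\xi\in R(B)$ and $a_\xi(B)=a_\xi(A)$. Hence $e(R(A))\subseteq R(B)\subseteq R(A)$, and (G2) for $e$ gives
$$e(R(B))=e(R(A)).\tag{10}$$
Therefore $e'(B)=e'(A)$.

*(G3).* Suppose $e'(A)=T\neq\emptyset$. Then $\max A=\max T$. Applying (10) with $B=T$, and then Lemma 2.1(a), we get
$$R(A)\subseteq Q:=\overline{e(R(T))}.$$
So $A$ is contained in
$$\{\alpha\in Y:\alpha\le\max T,\ \rho(\alpha,\max T)\subseteq Q\}.$$
This set depends only on $T$, and it is finite by (R2). ∎

## 5. Proofs of the main results

*Proof of Theorems A and B.* Start with the $1$-geometry $e(A)=\{\max A\}$ on $\omega$. Since $\square_\omega$ holds in ZFC, Proposition 4.2 gives a $2$-geometry on $\omega_1$. If $\square_{\omega_j}$ holds for $1\le j<n$, further applications give an $(n+1)$-geometry on $\omega_n$. In either case, Theorem 2.2 shows that the associated Haar system is an unconditional basis for every $1<p<\infty$.

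Now let $L_p(\mu)$ have density at most $\aleph_n$, where $n=1$ for Theorem A. By Maharam's theorem (see [L]), $L_p(\mu)$ is isometric to an $\ell_p$-sum of one-dimensional spaces and spaces $L_p(\Omega_{\kappa_i})$ with $\kappa_i\le\aleph_n$. Each $\kappa_i$ carries an $(n+1)$-geometry by restriction. By Theorem 2.2, the summands have unconditional bases with a common constant. Their union is an unconditional basis of the sum.

Finally, $V=L$ implies $\square_\kappa$ for every infinite cardinal $\kappa$ [J]. Together with the theorem of Enflo and Rosenthal, this gives the equivalence in Theorem B. ∎

*Proof of Corollary C.* The space $L_p(\Omega_{\mathfrak c})$ has density $\mathfrak c$. If $\mathfrak c=\aleph_1$, it has an unconditional basis by Theorem A. If $\mathfrak c=\aleph_{\omega+1}$ and $p\ne2$, it has none by [ER]. Both values of $\mathfrak c$ are consistent relative to ZFC.

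An ultrapower of $\ell_p$ or $L_p[0,1]$ over $\mathbb N$ is an $L_p(\mu)$ space of density at most $\mathfrak c$. Under the continuum hypothesis, Theorem A therefore applies to it. ∎

**Remark on the square hypotheses.** By Jensen's work [J], a failure of $\square_{\omega_j}$ with $j\ge1$ makes $\omega_{j+1}$ a Mahlo cardinal in $L$. So the existence of an $L_p(\mu)$ of density below $\aleph_\omega$ without an unconditional basis would have large cardinal strength.

On the other hand, Notaro [N2] shows, relative to a Mahlo cardinal, that consistently there is no $3$-ladder of size $\aleph_2$. In that model there is no $3$-geometry on $\omega_2$. To remove the square hypotheses from Theorem B, it would suffice to construct in ZFC a $k$-geometry on $\omega_n$ for some finite $k$ depending on $n$.
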